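\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{The Emergence of Heavy Networks and\\ the Price of Stability in Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a network design game each player connects two terminals by a path, and the cost of every edge is split evenly among its users. It has been open since 2004 whether, in an undirected graph, some Nash equilibrium always costs within a constant factor of the cheapest network. We show that the answer is no. There are undirected games with $n$ players whose \emph{only} pure Nash equilibrium costs $\Omega(\log\log n/\log\log\log n)$ times the optimum. The best previous lower bound on the price of stability was the constant $348/155$. Together with a recent $O((\log\log n)^2)$ upper bound, our result shows that the price of stability of undirected network design is $(\log\log n)^{\Theta(1)}$.

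The main tool is a catalyst: a crew of selfish players that enters a part of the network, induces a large group to change its path, and then leaves. A crew is expensive, but one crew serves arbitrarily many copies of a construction, and no equilibrium is possible while any copy remains unchanged.
\end{abstract}

\section{Introduction}

A \emph{network design game} is played by $n$ players on a graph with edge costs $c_e\ge 0$. Each player has two terminals and chooses a simple path between them. The \emph{load} $n_e$ of an edge is the number of chosen paths that contain it, and each of these players pays $c_e/n_e$ for it. The \emph{weight} of the resulting network is the total cost of the used edges, which equals the sum of all payments. A choice of paths is a (pure Nash) \emph{equilibrium} if no player can lower its payment by changing its own path. The \emph{price of stability} is the weight of the lightest equilibrium divided by the minimum weight of a network that connects the terminals of every player.

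We are interested in whether good networks can emerge without a planner. Gao and Zhou~\cite{GZ} raised this question for geometric spanners. They proved that agents who apply a simple local rule in any order obtain a sparse spanner whose weight exceeds that of the minimum spanning tree by a factor logarithmic in the aspect ratio. Their agents obey the rule, and incentives are left to future work. For agents who do minimize their own expenses, the basic question about weight is whether a network of nearly minimum weight can be stable at all.

Anshelevich et al.~\cite{ADKTWR} introduced network design games to study this question. They showed that the price of stability is at most $H(n)=1+\frac12+\dots+\frac1n$, and that this is tight in directed graphs. They left the undirected case open. Since then the central question has been whether the price of stability in undirected graphs is bounded by a constant.

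\paragraph{Our contribution.}
We answer this question in the negative. For every integer $r\ge2$ we construct an undirected game with at most $300^{8(4r)^r}$ players and the following properties (Theorem~\ref{thm:main}):
\begin{itemize}
\item The game has exactly one equilibrium.
\item The weight of this equilibrium is at least $r/8$ times the optimum.
\item Improving moves lead to this equilibrium from every initial network and in every order.
\end{itemize}
In terms of the number of players, the price of stability is $\Omega(\log\log n/\log\log\log n)$.

Heavy equilibria are easy to find. The difficulty is to exclude all the light ones. A path that is shared by many players tends to be stable, since a player who leaves it must buy the new path alone. We overcome this obstacle in two steps.

First we build a gadget with two arms, a \emph{lower} arm and a slightly shorter \emph{upper} arm. A large group of \emph{residents} travels between its two ends. The lower arm is a series of smaller gadgets with much smaller groups of residents, and so on for $r$ levels. All residents can share one path at the bottom of the construction. If instead each group takes its own upper arm, the weight grows by a factor $\Omega(r)$. No single resident wants to be the first to move to an empty upper arm.

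Second, we give each gadget a \emph{crew} that makes this move happen. The members of a crew are ordered, and consecutive members share a toll. The first members are \emph{sensors}. They travel on the lower arm, which is cheap while the residents use it. They draw in the remaining members, the \emph{builders}, who cover the upper arm one edge at a time until the residents prefer it. Once the residents have moved, the sensors pay more and leave, and the tolls make the builders follow them. A crew costs far more than its gadget. The key point is that it is free again when its work is done, so a single crew can serve a huge number of copies of the gadget. Its cost then becomes negligible.

\paragraph{Related work.}
Most progress has been on upper bounds for special cases. In a \emph{multicast} game all players have one terminal in common, and in a \emph{broadcast} game every other vertex is, in addition, the terminal of a player. For broadcast games the bound was reduced to $O(\log\log n)$ by Fiat et al.~\cite{FKLOS}, to $O(\log\log\log n)$ by Lee and Ligett~\cite{LL}, and to a constant by Bil\`o, Flammini and Moscardelli~\cite{BFM}. For multicast games Li~\cite{Li} proved $O(\log n/\log\log n)$, and Freeman, Haney and Panigrahi~\cite{FHP} obtained a constant on quasi-bipartite graphs. For arbitrary terminal pairs only lower-order improvements on $H(n)$ were known~\cite{DFKM,MMM}, until a recent preprint~\cite{RGR} proved $O((\log\log n)^2)$, as well as $O(\log\log n)$ for multicast games. We do not use any of these results in our proof.

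The best previous lower bound that we know of is $348/155\approx2.245$, due to Bil\`o, Caragiannis, Fanelli and Monaco~\cite{BCFM}. Kawase and Makino~\cite{KM} showed that the equilibrium of minimum potential can cost $\Omega(\sqrt{\log\log n})$ times the optimum. That bound concerns one particular equilibrium, and it holds in broadcast games, where a light equilibrium always exists.

Several of our ingredients have earlier sources. The nested gadgets are a variant of the recursive graphs of Imase and Waxman~\cite{IW} for online Steiner trees. Outside options that follow the harmonic series drive the directed example of~\cite{ADKTWR}. Very expensive edges are a standard way to control paths in undirected congestion games; see for example~\cite{ARV}. Lemma~\ref{lem:agree} is folklore. To our knowledge, the reusable crew and its chain of tolls are new.

\paragraph{Organization.}
Section~\ref{sec:game} defines the game. Section~\ref{sec:local} shows that in an equilibrium every player stays in the part of the graph intended for it. Section~\ref{sec:unique} analyzes the crews and determines the equilibrium. Section~\ref{sec:weight} bounds its weight and the number of players.

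\section{Nested gadgets and a catalyst for group moves}\label{sec:game}

Fix $r\ge2$ and let $\theta=1-1/r$, so that $\theta^i\ge1/4$ for $i\le r$. The length of a path is the sum of its edge costs. We use the estimates $\ln m\le H(m)\le\ln m+1$ and $H(30m)\le H(m)+\ln30$.

\paragraph{Gadgets.}
A gadget is a graph with two distinguished vertices, its \emph{poles}. We define gadgets of levels $0,\dots,r$, together with numbers $D_i$, $B_i$ and $p_i$. The level-$0$ gadget is a single edge of cost $1$, and $D_0=B_0=p_0=1$. For $i\ge1$ write $p=p_{i-1}$ and $D=D_{i-1}$, and put
\[
K=(300p)^r,\qquad h=20K,\qquad k=30K,\qquad M=2k+2.
\]
The level-$i$ gadget consists of two \emph{arms} that join its poles and are otherwise disjoint. Each arm is a series of $M$ \emph{pieces}, in which consecutive pieces share a pole. The pieces of the \emph{lower} arm are level-$(i-1)$ gadgets. The pieces of the \emph{upper} arm are single edges of cost $\theta D$, whose poles are their endpoints. We set
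\[
D_i=\theta MD,\qquad B_i=MB_{i-1},\qquad p_i=M(p+K+k)+h.
\]
The following facts are immediate by induction on $i$.

\begin{lemma}\label{lem:gadget}
In a level-$i$ gadget the distance between the poles is $D_i$, and every simple path between the poles has length at most $B_i$. The level-$0$ edges form a path of length $B_i$ through the poles of all nested gadgets. Moreover $D_i=\theta^iB_i\ge B_i/4$ and $B_i\le p_i$.
\end{lemma}

Let $\Gamma$ be the level-$r$ gadget, and put
\[
B=B_r,\qquad P=p_r,\qquad g=P^6,\qquad N=P^7.
\]
The graph of the game contains $N$ disjoint \emph{copies} of $\Gamma$. From now on a gadget means one of the gadgets nested in $\Gamma$, including $\Gamma$ itself. Thus each gadget is present once in every copy. The symbols $p,D,K,h,k,M$ refer to the level of the gadget under discussion.

\paragraph{Residents and crews.}
Let $Q$ be a gadget of level at least $1$. In every copy, $Q$ has $h$ \emph{residents}. These are players whose terminals are the poles of $Q$ in that copy. In addition $Q$ has one \emph{crew}, common to all copies, of $T=M(K+k)$ players called its \emph{members}.

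To describe the crew we define a sequence $y_0,\dots,y_T$ of vertices of $Q$. A \emph{pass} over an arm goes from one end of the arm to the other in $M$ steps, each step going from one pole of a piece to its other pole. Starting at a pole of $Q$, the sequence makes $K$ passes back and forth over the lower arm, and then $k$ passes back and forth over the upper arm. Member $t$, for $1\le t\le T$, corresponds to the step from $y_{t-1}$ to $y_t$, and is \emph{assigned} to the piece of this step. The first $MK$ members are \emph{sensors} and the others are \emph{builders}. Define
\[
\begin{array}{lll}
a_t=\dfrac{D}{5K}, & b_t=\dfrac{D}{j+p} & \text{for a sensor in the $j$-th \emph{last} pass over the lower arm},\\[3mm]
a_t=\dfrac{\theta D}{j}, & b_t=0 & \text{for a builder in the $j$-th pass over the upper arm}.
\end{array}
\]
The number $a_t$ will be an upper bound on the cost of travel when member $t$ ought to enter a copy, and $b_t$ will be a lower bound when it ought to leave. With $\delta=D/(100K)$ and $G_0=0$, let
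\begin{equation}\label{eq:toll}
G_t=G_{t-1}+2(b_t-a_t-2\delta),\qquad
\beta_t=\tfrac12G_{t-1}+G_t+a_t+\delta .
\end{equation}

\begin{lemma}\label{lem:tolls}
Every sensor $t$ satisfies $b_t>2a_t+2\delta$. Every member $t$ satisfies $0\le G_t\le2P^2$ and $0<\beta_t\le4P^2$.
\end{lemma}
\begin{proof}
Since $p\le K$, a sensor has $b_t\ge D/(2K)$, whereas $2a_t+2\delta=0.42\,D/K$. So $G_t$ increases along the sensors and decreases along the builders. For nonnegativity it suffices to check $G_T$. Summing~\eqref{eq:toll} gives
\begin{align*}
\frac{G_T}{2MD}
&=\sum_{j=1}^K\frac1{j+p}-\frac15-\theta H(k)-\frac{62}{100}\\
&\ge H(K)-H(p)-\theta H(K)-\ln30-1\\
&=\frac{H(K)}r-H(p)-\ln30-1\\
&\ge\ln(300p)-\ln p-\ln30-2=\ln10-2>0 .
\end{align*}
For the upper bounds, $MK\le P$ and $D\le P$ give $G_t\le2MKD\le2P^2$. Since $a_t,\delta\le P$, we get $\beta_t\le3P^2+2P\le4P^2$.
\end{proof}

\paragraph{Attaching the crews.}
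For each crew we add the following vertices and edges.
\begin{enumerate}
\item In each copy $\nu$ and for each $0\le t\le T$, a new vertex $d_t^\nu$ is joined to $y_t$ by \emph{toll edge $t$}, of cost $G_t$.
\item Member $t$ has two new vertices $s_t,s'_t$ as its terminals. They are joined by its \emph{home edge}, of cost $2g+\beta_t$.
\item For each copy $\nu$ there are two \emph{links} $s_td_{t-1}^\nu$ and $s'_td_t^\nu$, each of cost $g$.
\end{enumerate}
Links and home edges are called \emph{long}. This completes the definition of the game.

In a given copy, the players that \emph{belong} to a gadget $Q$ are the residents in that copy and the crew members of $Q$ and of all gadgets nested in $Q$. By induction there are at most $p_i$ of them if $Q$ has level $i$. In particular each copy has at most $P$ residents, and all crews together have at most $P$ members. The players that belong to a piece of a lower arm are also said to be \emph{assigned} to that piece. So a lower piece has at most $p+K\le k$ assigned players, and an upper piece has $k$.

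\section{Equilibrium paths are local}\label{sec:local}

Throughout this section and the next we fix an arbitrary equilibrium. When we describe a deviation by a walk, the player takes a simple path contained in that walk, which can only cost less. We first show that the long edges are used only as intended.

\begin{lemma}\label{lem:long}
The path of every resident lies in its own copy of $\Gamma$. No long edge is shared. Every member $t$ either uses its home edge or \emph{visits} a copy $\nu$, which means that its path consists of the link $s_td_{t-1}^\nu$, toll edge $t-1$, a path from $y_{t-1}$ to $y_t$ in that copy of $\Gamma$, toll edge $t$, and the link $d_t^\nu s'_t$.
\end{lemma}
\begin{proof}
A resident pays at most $P$, because it could take the upper arm of its gadget. Member $t$ pays at most $2g+\beta_t\le3g$, because it could take its home edge. Hence the weight of the equilibrium is at most $NP^2+3gP=g(P^3+3P)$, and at most $2P^3$ long edges are used.

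If a resident uses long edges, the first one on its path is a link attached to its own copy. Such residents therefore come from at most $2P^3$ copies, and every long edge has load at most $2P^4+P\le3P^4$. Each user of a long edge pays at least $g/(3P^4)>P$ for it. So no resident uses a long edge.

Let $m\le P$ be the number of members of all crews. The members pay the entire cost of the used long edges, and together they pay at most $2mg+4P^3<(2m+1)g$. Each of their $2m$ terminals is incident only to long edges, and at least one of these is used. A long edge costs at least $g$ times the number of member terminals incident to it. It follows that every member terminal is incident to \emph{exactly} one used edge.

Consequently no path has a member terminal as an interior vertex, and a long edge can be used only by the member at whose terminal it ends. The only neighbors of $d_t^\nu$ are $y_t$ and member terminals, and different copies are connected only through member terminals. The paths thus have the stated form.
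\end{proof}

We call the part of a player's path inside a copy of $\Gamma$ its \emph{route}. By Lemma~\ref{lem:long}, toll edge $t$ of a copy can be used only by members $t$ and $t+1$ of its crew. Each of them uses it exactly when it visits that copy.

\begin{lemma}\label{lem:agree}
If two routes contain the same two vertices, then they use the same subpath between these vertices.
\end{lemma}
\begin{proof}
Suppose the two subpaths have different edge sets $R$ and $R'$. Both $R\setminus R'$ and $R'\setminus R$ are nonempty, and all edges of $\Gamma$ have positive cost. The first player does not gain by replacing $R$ with $R'$, so
\[
\sum_{e\in R\setminus R'}\frac{c_e}{n_e}\le\sum_{e\in R'\setminus R}\frac{c_e}{n_e+1}<\sum_{e\in R'\setminus R}\frac{c_e}{n_e}.
\]
The second player gives the reverse strict inequality, a contradiction.
\end{proof}

\begin{lemma}\label{lem:local}
If a player is assigned to a piece and has a route, then this route lies in that piece.
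\end{lemma}
\begin{proof}
Fix a copy and an arm of a gadget. Say that a route \emph{crosses} a piece if it contains a path inside the piece between its two poles. A piece meets the rest of the copy only in its poles, and an arm only in its two ends. This has two consequences.
\begin{enumerate}
\item If a player is assigned to a piece $Y$ of the arm and its route leaves $Y$, then the route contains a path outside $Y$ between the poles of $Y$. This path crosses all the other $M-1$ pieces of the arm.
\item If a player is assigned to no piece of the arm, then its route does not end at an interior vertex of the arm. So if it uses an edge of the arm, it crosses all $M$ pieces.
\end{enumerate}

Suppose that a player $x$ assigned to $Y$ leaves $Y$. By (1) and Lemma~\ref{lem:agree}, no route crosses $Y$. By (1) and (2), an edge of another piece $Y'$ of the arm can then be used only by players assigned to $Y$ or to $Y'$. Its load is thus at most $2k$.

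Let $\ell$ be the distance between the poles inside a piece of this arm. For its path outside $Y$, player $x$ pays at least $(M-1)\ell/(2k)>\ell$. It could replace that path by a shortest path inside $Y$ and pay at most $\ell$ for it. This contradicts equilibrium.
\end{proof}

In particular, the residents of a gadget stay inside that gadget. By Lemma~\ref{lem:agree}, those in the same copy all take the same path.

\section{The game has a unique equilibrium}\label{sec:unique}

We now determine the equilibrium, working from the outermost gadget inward. Call a gadget $Q$ of level at least $1$ \emph{settled} if its residents use its upper arm in every copy and all members of its crew use their home edges.

In Lemmas~\ref{lem:leave}--\ref{lem:gather} we fix a gadget $Q$ of level at least $1$ and assume that all gadgets properly containing $Q$ are settled. The residents and crews of those gadgets then use no edge of $Q$. By Lemma~\ref{lem:local}, neither do the residents and crews of gadgets that are edge-disjoint from $Q$. So, again by Lemma~\ref{lem:local}, in every copy:
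\begin{itemize}
\item An edge of a lower piece of $Q$ is used only by players belonging to that piece (at most $p$), by sensors of $Q$ assigned to it (at most one per pass), and possibly by the $h$ residents of $Q$.
\item The route of every builder of $Q$ that visits the copy is the single edge to which it is assigned.
\end{itemize}
Call a copy \emph{high} or \emph{low} according to whether the residents of $Q$ use the upper or the lower arm in it. Members now means members of the crew of $Q$.

\begin{lemma}\label{lem:leave}
Suppose that member $t$ visits a copy, and that either $t=1$ or member $t-1$ does not visit this copy. Then member $t$ pays less than $b_t$ for its route. In particular, it is not a builder.
\end{lemma}
\begin{proof}
Member $t$ pays all of toll $t-1$ and at least half of toll $t$. If it pays at least $b_t$ for its route, then by~\eqref{eq:toll} its total payment is at least
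\[
2g+G_{t-1}+\tfrac12G_t+b_t
=2g+\beta_t+\tfrac12(G_{t-1}-G_t)+b_t-a_t-\delta
=2g+\beta_t+\delta .
\]
It would then prefer its home edge. The last claim holds because builders have $b_t=0$.
\end{proof}

\begin{lemma}\label{lem:high}
No member visits a high copy.
\end{lemma}
\begin{proof}
Otherwise let $t$ be the member of smallest index that visits some fixed high copy. By Lemma~\ref{lem:leave} it is a sensor, say in the $j$-th last pass. Its route lies in its piece and has length at least $D$. Only $j$ sensors of index at least $t$ are assigned to this piece, and the residents of $Q$ do not use it. So every edge of the route has load at most $j+p$, and member $t$ pays at least $D/(j+p)=b_t$ for it. This contradicts Lemma~\ref{lem:leave}.
\end{proof}

\begin{lemma}\label{lem:gather}
If there is a low copy, then there is a low copy that all members visit.
\end{lemma}
\begin{proof}
We first bound what a member $t$ would pay for its route if it moved to a low copy. A sensor can follow the residents of $Q$ across its piece. By Lemma~\ref{lem:gadget} this path has length at most $4D$, so the sensor pays at most $4D/h=a_t$. Now let $t$ be a builder in the $j$-th pass, and suppose that members $1,\dots,t-1$ all visit the copy. Then $j-1$ earlier builders use its edge, so it pays at most $\theta D/j=a_t$.

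Member $1$ could visit a low copy for at most $2g+G_1+a_1<2g+\beta_1$. So it does not use its home edge. It visits some copy $\nu$, which is low by Lemma~\ref{lem:high}. We show by induction that all members visit $\nu$. Suppose that members $1,\dots,t$ do and member $t+1$ does not.

If member $t+1$ uses its home edge, it could move to $\nu$, share toll $t$ with member $t$, and pay at most
\[
2g+\tfrac12G_t+G_{t+1}+a_{t+1}<2g+\beta_{t+1}.
\]
So member $t+1$ visits another copy $\nu'$, which is low by Lemma~\ref{lem:high}. By Lemma~\ref{lem:leave} it is a sensor, and hence so is member $t$.

At present member $t$ pays all of toll $t$, so its payment is at least $2g+\frac12G_{t-1}+G_t$. In $\nu'$ it would share toll $t$ with member $t+1$ and pay at most $2g+G_{t-1}+\frac12G_t+a_t$. It would save at least
\[
\tfrac12(G_t-G_{t-1})-a_t=b_t-2a_t-2\delta,
\]
which is positive by Lemma~\ref{lem:tolls}. This contradiction completes the induction.
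\end{proof}

\begin{theorem}\label{thm:unique}
The game has exactly one equilibrium. In it, every resident uses the upper arm of its gadget and every crew member uses its home edge. Every maximal sequence of improving moves ends in this equilibrium.
\end{theorem}
\begin{proof}
Consider any equilibrium, and a gadget $Q$ of level at least $1$ such that all gadgets properly containing it are settled. Suppose that there is a low copy. By Lemma~\ref{lem:gather}, some low copy is visited by all members. In that copy a resident of $Q$ uses a path of length at least $MD$, whose edges have load at most $h+K+p\le22K$. It pays at least $MD/(22K)$. But every edge of the upper arm carries $k=30K$ builders, so on the upper arm it would pay
\[
\frac{\theta MD}{k+1}<\frac{MD}{30K}.
\]
This contradicts equilibrium. Hence all copies are high, and by Lemma~\ref{lem:high} all members use their home edges. So $Q$ is settled. By downward induction on the level, all gadgets of level at least $1$ are settled. This determines the path of every player, so there is at most one equilibrium.

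When one player changes its path, Rosenthal's potential~\cite{Ros} $\sum_ec_eH(n_e)$ changes by exactly the change in that player's payment. There are finitely many choices of paths, so every maximal sequence of improving moves is finite and ends in an equilibrium. This proves existence and the last claim.
\end{proof}

\section{Weight and size of the equilibrium network}\label{sec:weight}

It remains to compare the equilibrium with the optimum and to count the players.

\begin{theorem}\label{thm:main}
For every integer $r\ge2$ there is an undirected network design game with at most $300^{8(4r)^r}$ players whose unique equilibrium has weight at least $r/8$ times the optimum. Consequently, for all sufficiently large $n$ there is an undirected game with $n$ players and price of stability
\[
\Omega\!\left(\frac{\log\log n}{\log\log\log n}\right).
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:gadget}, the level-$0$ edges of all copies connect the terminals of all residents. Together with the home edges they form a feasible network, of weight at most
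\[
NB+3gP=N(B+3)\le2NB.
\]
By Theorem~\ref{thm:unique}, the equilibrium contains all upper arms, and these are edge-disjoint. Each copy has $B/B_i$ gadgets of level $i$, and the upper arm of each has length $\theta^iB_i$. The weight of the equilibrium is therefore at least
\[
NB\sum_{i=1}^r\theta^i\ge\frac{rNB}{4},
\]
which is at least $r/8$ times the optimum.

To count the players, note that $M\le62K$ and $p+K+k\le32K$, so $p_i\le2004K^2$. Writing $q_i=300p_i$, we have $K=q_{i-1}^r$ and $q_{i-1}\ge300$. Hence
\[
q_i\le300\cdot2004\,q_{i-1}^{2r}\le q_{i-1}^{2r+3}\le q_{i-1}^{4r}.
\]
Thus $P\le300^{(4r)^r}$, and the game has at most $NP=P^8\le300^{8(4r)^r}$ players.

Given $n$, take the largest $r$ for which this bound is at most $n$. Then $r=\Theta(\log\log n/\log\log\log n)$. To reach exactly $n$ players, add players whose terminals are the two ends of a new isolated edge of cost $0$. This changes neither the equilibrium weight nor the optimum.
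\end{proof}

The light network in this proof is already a good spanner for the residents: it connects each of them with stretch at most $4$. In the equilibrium each resident has a shortest path. Although no player cares about distance for its own sake, selfish moves force these shortest paths to be built, and they account for the excess weight.

\section{Conclusion and future work}

We have shown that under fair cost sharing in undirected graphs, it may happen that no network within a constant factor of the minimum weight is stable. Neither a good initial design nor a good order of moves can prevent this. Combined with the $O((\log\log n)^2)$ upper bound of~\cite{RGR}, Theorem~\ref{thm:main} shows that the worst-case price of stability is $(\log\log n)^{\Theta(1)}$, with an exponent between $1$ and $2$. Its exact order remains open.

Our crews rely on each member having two terminals of its own, so the construction does not apply to multicast games. It would be interesting to know whether a catalyst can be built when all paths end at a common root. The links also make our graphs far from planar or Euclidean. Whether light equilibria always exist in the geometric setting of~\cite{GZ} is a further open question.

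\end{document}
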